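# A SECOND ORDER MACROSCOPIC CONGESTION MODEL: ONSET, PROPAGATION AND GLOBAL STABILITY OF SATURATED ZONES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the inertial hard congestion model proposed by Maury, Roudneff-Chupin and Santambrogio: matter moves freely while its density is below $1$, and a pressure appears where this value is reached. We prove classical well-posedness results in every dimension $d\ge2$, without symmetry. For generic smooth data, the flow continues past the first saturation time $t_*$, uniquely among classical solutions obeying scale-invariant bounds. The saturated zone is born as an explicit ellipsoid of size $\sqrt{t-t_*}$, and the pressure jumps at once to an explicit positive value. In the plane, all small compactly supported perturbations of a convergent flow go through saturation and remain classical for all time, with an asymptotically self-similar front. The proofs rest on the fact that, although there is no viscosity, the boundary of the saturated zone solves a nonlocal parabolic system.

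## 1. Introduction

Macroscopic descriptions of crowds and granular media treat congestion in one of two ways. In soft models, a repulsive pressure grows with the density. In hard models, the density must stay below a maximal value, say $1$, and nothing happens until this value is reached. Maury, Roudneff-Chupin and Santambrogio [17] introduced a hard model of first order in time, in which a desired velocity is projected onto the cone
$$C_\rho=\Big\{v:\ \int v\cdot\nabla q\le0\ \text{ for all } q\in H^1 \text{ with } q\ge0,\ q=0\text{ a.e. on }[\rho<1]\Big\}.$$
In their last section they proposed its inertial counterpart, as a description of granular flows in any dimension:
$$\begin{cases}\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=0,\\ 0\le\rho\le1,\qquad p\ge0,\qquad p(1-\rho)=0,\qquad u^+=P_{C_\rho}u^-.\end{cases}\tag{1.1}$$

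In dimension one, these equations go back to Bouchut, Brenier, Cortes and Ripoll [4]. Weak solutions were built by Berthelin [1] and derived from inelastic hard rods by Perrin [19]; soft approximations are studied in [3]. In higher dimension, Berthelin [2] obtained weak solutions of a multidimensional version by directional splitting. Maury and Preux [16] proposed a numerical scheme and stressed that the weak formulation does not select a solution. With viscosity, weak solutions are due to Lions and Masmoudi [13], and strong one-dimensional solutions with an interface to Dalibard and Perrin [6]. For a related two-dimensional shallow water problem, Iguchi and Lannes [12] proved a priori estimates.

To our knowledge, no well-posedness result is available for (1.1) in dimension $d\ge2$ when a free zone and a saturated zone exchange mass. The saturated zone is then filled with an incompressible Euler fluid. Its boundary is a shock, which absorbs matter and creates vorticity. When the data are smooth, this shock starts from a point, with infinite speed and infinite curvature.

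We treat three stages of this evolution.

1. *Propagation.* A front which is already formed has a unique local evolution (Theorem 2.4). This is the counterpart for (1.1) of Majda's theorem on shock fronts [15].
2. *Onset.* Generic smooth flows continue uniquely past their first saturation time (Theorem 2.5, Proposition 2.6). This is the counterpart of the shock development problem [5].
3. *Large time.* In the plane, all data near an explicit convergent flow give global solutions (Theorem 2.7).

Several tools are borrowed. Maximal regularity is a standard approach to Hele-Shaw problems [7], and the vorticity jump (2.2) is of the type computed by Hayes [9]. At the onset we use harmonic moments, as in Richardson [20], and an obstacle problem; both devices appear in the study of shallow water entry by Howison and Oliver [10]. The large time profile is a Noh solution [18], whose linear stability in gas dynamics is analysed in [11].

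Section 2 derives the parabolic system and states the results. Section 3 deals with an existing front, Section 4 with the onset of congestion, and Section 5 with the convergent flow. Section 6 discusses limitations and extensions.

## 2. The Eulerian model and its parabolic formulation

### 2.1. Eulerian model

We fix $d\ge2$ and $\beta\in(0,1)$. The data $\rho_0,u_0$ are smooth on $\mathbb R^d$, bounded together with all their derivatives, and satisfy $0<\inf\rho_0\le\sup\rho_0<1$. The *free flow* $(\varrho,V)$ ignores the constraint:
$$V(t,a+tu_0(a))=u_0(a),\qquad \varrho(t,a+tu_0(a))=\frac{\rho_0(a)}{\det(I+t\nabla u_0(a))}.$$
It is admissible as long as
$$\Psi(t,a):=\det(I+t\nabla u_0(a))-\rho_0(a)\ge0 .$$
By Hadamard's inversion theorem, it is smooth on $\mathbb R^d$ during that time and slightly beyond.

Suppose that a saturated zone $\Omega_t$, with outer normal $n$, is surrounded by the free flow. Write the normal speed of $\partial\Omega_t$ as $V\cdot n+\mu$. The Rankine–Hugoniot conditions for the inner traces are
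$$u=V+(1-\varrho)\mu\,n,\qquad p=\varrho(1-\varrho)\mu^2 .\tag{2.1}$$
The front dissipates energy at the rate $\varrho\mu|u-V|^2/2$ per unit area, so we require $\mu>0$.

**Definition 2.1.** A *classical solution* on a time interval consists of bounded open sets $\Omega_t$ and a triple $(\rho,u,p)$ with the following properties. All bounds are local in time.

- The boundary $\partial\Omega_t$ is the image of a closed manifold by an embedding $X(t,\cdot)$. The map $X$ is jointly $C^2$, and $X,\partial_tX$ are bounded in $C^{3+\beta}$, $C^{2+\beta}$.
- Outside $\Omega_t$, $(\rho,u,p)=(\varrho,V,0)$. The free flow is smooth near this closed region, and $0<\varrho<1$ on it.
- In $\Omega_t$, $\rho=1$, $p\ge0$, and $(u,p)$ solves the incompressible Euler equations. Up to the boundary, $u$ is jointly $C^1$ and bounded in $C^{1+\beta}$, and $p(t)$ is $C^1$.
- Conditions (2.1) hold with $\mu>0$.

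**Remark 2.2.** A classical solution solves (1.1) in the sense of distributions. The collision law holds because $u$ is continuous in time with values in $L^2_{loc}$, and $\int u\cdot\nabla q=0$ for $q\in H^1_0(\Omega_t)$. Prescribing the free flow outside is natural: since $\mu>0$, a particle lying outside $\Omega_t$ has never met the front.

Let $\mathbf t$ be tangent to the front, and set $\omega_u=\mathbf t\cdot\partial_nu-n\cdot\partial_{\mathbf t}u$ and $j=(1-\varrho)\mu$. The derivative $\mathcal D=\partial_t+(V+\mu n)\cdot\nabla$ follows the front, and
$$\partial_t+u\cdot\nabla=\mathcal D-\varrho\mu\,\partial_n,\qquad \mathcal DV=\mu\,\partial_nV,\qquad \mathbf t\cdot\mathcal Dn=-n\cdot\partial_{\mathbf t}V-\partial_{\mathbf t}\mu .$$
Inserting $u=V+jn$ and $p=\varrho\mu j$, we find that the tangential part of the Euler equation on the front is equivalent to
$$\varrho\,\omega_u=\omega_V-(1-\varrho)\,\partial_{\mathbf t}j .\tag{2.2}$$

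### 2.2. Parabolic formulation

One change of variables serves for the whole paper. Given a time origin $t_*$ and a smooth curve $\xi(t)$, set
$$s=t-t_*,\quad \tau=\log s,\quad R=\sqrt{s(1+s)},\quad \kappa=\frac s{1+s},\quad x=\xi(t)+Ry,$$
$$u=\xi'+\sqrt\kappa\,w,\qquad V=\xi'+\sqrt\kappa\,W,\qquad 1-\varrho=\kappa h,\qquad e=R\,\xi''\cdot y .$$
In these variables we write $p$ for $p+e$, and $\mu$ for $\sqrt\kappa\,\mu$. Let
$$\vartheta=\frac{1+\kappa}2,\qquad c=\frac{1-\kappa}2,\qquad b=\kappa w-\vartheta y,\qquad B=\kappa W-\vartheta y .$$
The rescaled zone $O_\tau$ has a boundary $\Gamma_\tau$ moving with normal speed $B\cdot n+\mu$. The momentum equation becomes
$$\partial_\tau w+b\cdot\nabla w+cw+\nabla p=0\ \text{ in }O_\tau,\qquad w=g:=W+h\mu n\ \text{ on }\Gamma_\tau.\tag{2.3}$$
For a classical solution $\operatorname{div}w=0$, so that $p=p_1+\kappa p_2$, where
$$\begin{cases}\Delta p_1=0,&p_1|_{\Gamma_\tau}=\varrho h\mu^2+e,\\ -\Delta p_2=\operatorname{tr}\big((\nabla w)^2\big)-(\operatorname{div}w)^2,\quad&p_2|_{\Gamma_\tau}=0.\end{cases}\tag{2.4}$$

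We now take (2.4) as the definition of $p$, and replace incompressibility by an equation on the front. Let $\mathcal D=\partial_\tau+(B+\mu n)\cdot\nabla$, let $H=\operatorname{div}_\Gamma n$, and set
$$\begin{aligned}\mathcal R&:=n\cdot\mathcal Dg+c\,n\cdot g+\varrho\mu\operatorname{div}_\Gamma g+\partial_np\\&\;=h\,\mathcal D\mu+\varrho h\mu^2H+\partial_np+(\text{a smooth function of }\tau,y,n,\mu).\end{aligned}\tag{2.5}$$

**Lemma 2.3.** *If (2.3) and (2.4) hold, with the regularity of Definition 2.1, then $\theta=\operatorname{div}w$ satisfies*
$$\varrho\mu\,\theta=\mathcal R\ \text{ on }\Gamma_\tau,\qquad(\partial_\tau+b\cdot\nabla)\theta=\kappa\theta(1-\theta)\ \text{ along characteristics}.$$

*Proof.* On the front, $\partial_\tau+b\cdot\nabla=\mathcal D-\varrho\mu\,\partial_n$ and $n\cdot\partial_nw=\theta-\operatorname{div}_\Gamma g$. The first identity is therefore the normal component of (2.3). Since $\nabla p$ is $C^1$ in space, $\nabla w$ solves the differentiated equation along characteristics. The trace of that equation is the second identity. ∎

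So classical solutions satisfy $\mathcal R=0$. Conversely, $\mathcal R=0$ propagates the condition $\operatorname{div}w=0$.

### 2.3. Notations and statement of the main results

Let $D$ be a smooth bounded open set, with boundary $S$ and outer normal $\nu$. We write $\Gamma_\tau=\{z+\eta(\tau,z)\nu(z):z\in S\}$. Extend $\eta\nu$ constantly along normals, multiply by a fixed cut-off, and add the identity. For small $\eta$ this gives a diffeomorphism $\Phi:\overline D\to\overline{O_\tau}$, by which we pull back all functions. With $Y=(\eta,\mu)$, the motion of the front, the equation $\mathcal R=0$ and (2.3) read
$$\begin{cases}Y'=F(\tau,Y)+\kappa\,G(\tau,Y,w),\\ \partial_\tau w+\mathbf a\cdot\nabla w+cw=f\ \text{ in }D,\qquad w=g\ \text{ on }S.\end{cases}\tag{2.6}$$
Here
$$F_1=\frac{B\cdot n+\mu}{\nu\cdot n},\quad G=\Big(0,-\frac{\partial_np_2}h\Big),\quad f=-(\nabla p)\circ\Phi,\quad \mathbf a=(\nabla\Phi)^{-1}(b-\partial_\tau\Phi),$$
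and $F_2$ is read from (2.5). In $\mathbf a$ and $\mathcal D$ we replace $\partial_\tau\eta$ by $F_1$. Then $\mathcal D=\partial_\tau+\mathbf v\cdot\nabla_S$, and $\mathbf v$, $F_1$, $g$ are smooth functions of $(\tau,z,\eta,\nabla\eta,\mu)$.

We denote by $|\cdot|_j$ the norm of $C^{j+\beta}(\overline D)$, and by $\|\cdot\|_j$ the norm of
$$E_j=C^{j+1+\beta}(S)\times C^{j+\beta}(S).$$
Bounds on time derivatives in these spaces are understood as Lipschitz bounds. The theorems below are stated in the original variables.

**Theorem 2.4 (Propagation).** *Let $\Omega_0$ be smooth and bounded. Let $v_0$ be a smooth divergence-free field on $\overline{\Omega_0}$ which satisfies the first relation in (2.1), for some $\mu_0>0$, as well as (2.2). Assume that the solution of $-\Delta p_0=\operatorname{tr}((\nabla v_0)^2)$ with boundary value $\rho_0(1-\rho_0)\mu_0^2$ is positive. Then for a short time there is a unique classical solution starting from $(1,v_0)$ in $\Omega_0$ and $(\rho_0,u_0)$ outside.*

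We call the datum $(\rho_0,u_0)$ *nondegenerate* if there is a point $(t_*,a_*)$ at which
$$\Psi=0,\qquad\partial_t\Psi<0,\qquad D_a^2\Psi>0,$$
and if $\Psi$ has a positive infimum on $[0,t_*]\times\mathbb R^d$ outside each neighbourhood of this point. We then set $V_*=u_0(a_*)$, $x_*=a_*+t_*V_*$, and
$$\alpha=\partial_t\varrho(t_*,x_*)>0,\qquad q(y)=-\tfrac12D^2\varrho(t_*,x_*)(y,y)=\sum_iq_iy_i^2,$$
where $q_i>0$ in suitable orthonormal coordinates. Define $p_*>0$, a quadratic form $Q$ and an ellipsoid $\mathcal E$ by
$$\sum_{i=1}^d\sqrt{\alpha^2+16p_*q_i}=(d+4)\alpha,\qquad Q(y)=\sum_{i=1}^d\frac{\sqrt{\alpha^2+16p_*q_i}-\alpha}{8p_*}\,y_i^2,\qquad\mathcal E=[Q<1].$$
The first equation has exactly one solution, by monotonicity.

A classical solution defined for $t>t_*$ has a *regular onset* if the following bounds hold as $s\to0$, in the variable $s^{-1/2}(x-x_*)$:

- the sets $\Omega_t$ stay in a fixed ball and are uniformly $C^{3+\beta}$ domains (graph charts of fixed size and bounded norm);
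- $s^{1/2}\mu$ is bounded in $C^{2+\beta}$, and $s^{-1/2}(u-V_*)$ is bounded in $C^{1+\beta}$ on the saturated zone.

No limiting shape or topology is prescribed. Glued to the free flow for $t\le t_*$, such a solution is bounded and solves (1.1) away from one point, hence everywhere.

**Theorem 2.5 (Onset).** *For a nondegenerate datum, there is $\delta>0$ such that (1.1) has a unique classical solution with a regular onset on $(t_*,t_*+\delta]$. As $s=t-t_*\to0$, the surface $s^{-1/2}(\partial\Omega_t-x_*)$ is $O(\sqrt s)$-close to $\partial\mathcal E$ in $C^{3+\beta}$, and in $\Omega_t$*
$$p=p_*+O(\sqrt s),\qquad u=V_*+\big(\nabla V(t_*,x_*)+p_*D^2Q\big)(x-x_*)+O(s).$$

**Proposition 2.6.** *Consider the data equal to a given constant state $(\rho_\infty,0)$ outside a given ball. Each of them with $u_0\not\equiv0$ saturates in finite time. The nondegenerate ones form an open dense set for the $C^\infty$ topology.*

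**Theorem 2.7 (Global existence).** *Let $d=2$, $0<\lambda<1$, $k=(1-\lambda)/\lambda$, and*
$$\bar\rho_0=\lambda^2,\qquad\bar u_0(x)=-\frac{(1-\lambda)\,x}{\sqrt{\lambda^2|x|^2+1/4}} .$$
*Fix a ball, $\gamma\in(\frac12,1)$ and $\varepsilon>0$. Suppose that $(\rho_0-\bar\rho_0,u_0-\bar u_0)$ is supported in the ball and lies in a small enough $C^\infty$ neighbourhood of zero. Then the datum is nondegenerate, and the solution of Theorem 2.5 extends uniquely to a classical solution on $(t_*,\infty)$.*

*At all times $|u|+|p-k|\le\varepsilon$ in $\Omega_t$. As $t\to\infty$, the curve $t^{-1}\partial\Omega_t$ converges to the unit circle in $C^{2+\beta}$, and $(u,p)\to(0,k)$ uniformly on the front, both at the rate $O(t^{-\gamma})$.*

## 3. Existence result for a front which is already formed

In this section, the *coefficients* $W,h,e$ are smooth near $S$ with bounded derivatives, and $h,\varrho$ have positive lower bounds there. We fix a smooth state $Y_*=(0,\mu_*)$ with $\mu_*>0$, set $Z=Y-Y_*$, and write
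$$F(\tau,Y)=F(\tau,Y_*)+L(\tau)Z+N(\tau,Z),\qquad L(\tau)=\partial_YF(\tau,Y_*).$$

### 3.1. Technical lemmas

**Lemma 3.1 (Nonlinear terms).** *There is $r_0>0$ with the following property. Let $(Z,w)$ and $(\tilde Z,\tilde w)$ both satisfy $\|Z\|_1\le r_0$ and $\|Z\|_2,|w|_1\le M$. Then*
$$\|N\|_1\le C\|Z\|_1\|Z\|_2,\qquad\|N-\tilde N\|_0\le C(\|Z\|_1+\|\tilde Z\|_1)\|Z-\tilde Z\|_1,$$
$$\|G\|_1\le C|w|_1^2,\qquad\|G-\tilde G\|_0\le C_M(\|Z-\tilde Z\|_0+|w-\tilde w|_0),$$
$$|(\mathbf a,f)(Y,w)-(\mathbf a,f)(Y_*,0)|_1\le C_M(\|Z\|_2+\kappa),$$
$$|(\mathbf a,f)-(\tilde{\mathbf a},\tilde f)|_0\le C_M(\|Z-\tilde Z\|_1+\kappa|w-\tilde w|_0).$$
*The constant $C$ does not depend on $M$. All these maps are Lipschitz with respect to $\kappa$ and to finitely many derivatives of the coefficients, hence with respect to $\tau$.*

*Proof.* For the problem $\Delta p=\operatorname{div}\varphi$ in $D$, $p=\psi$ on $S$, the Schauder estimates [8] give
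$$|p|_{j+1}\le C(|\varphi|_j+\|\psi\|_{C^{j+1+\beta}}),\qquad j=0,1.$$
The pull-back by $\Phi$ replaces $\Delta$ by $\operatorname{div}(A\nabla\cdot)$, where $A$ is a smooth function of $\nabla\Phi$, close to the identity. By a Neumann series, the solution operator between these spaces depends smoothly on small $\eta\in C^{j+1+\beta}$.

The source of $p_2$ is the quadratic form of the symmetric expression
$$\operatorname{tr}(\nabla v\nabla w)-\operatorname{div}v\operatorname{div}w=\operatorname{div}(v\cdot\nabla w-v\operatorname{div}w).$$
Inside the last divergence $v$ is not differentiated, so differences only cost $|w-\tilde w|_0$. All other operations are products and compositions with smooth functions. This proves that $F$ is smooth from a ball of $E_1$ to $E_0$, and gives every estimate except the first.

For the first one, the product, composition and Schauder estimates also hold for the norms $\|\cdot\|_{C^{j+\beta}}+\epsilon\|\cdot\|_{C^{j+1+\beta}}$, uniformly in $\epsilon\in(0,1]$. Taylor's formula in these norms gives $\epsilon\|N\|_1\le C(\|Z\|_1+\epsilon\|Z\|_2)^2$ on a fixed ball. Take $\epsilon=\|Z\|_1/\|Z\|_2$. ∎

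**Lemma 3.2 (Parabolicity).** *Let $L=L(\tau_*)$ for some $\tau_*$, and let $j\in\{0,1\}$. Let $\Theta$ be jointly continuous and locally bounded in $E_j$. On an interval of length at most $1$ starting at $\tau_0$, the solution of $Z'=LZ+\Theta$ satisfies*
$$\sup\big(\|Z\|_{j+1}+\|Z'\|_j\big)\le C\big(\|Z(\tau_0)\|_{j+1}+\sup\|\Theta\|_j\big).\tag{3.1}$$
*If all eigenvalues of $L$ have real part smaller than $\sigma$, then (3.1) holds on intervals of any length, with every norm multiplied by $e^{-\sigma\tau}$. On $(-\infty,\tau_1]$, if $e^{-\sigma\tau}\Theta$ is bounded, there is then a unique solution with $e^{-\sigma\tau}Z$ bounded. It obeys the estimate without the initial term.*

*Proof.* The Dirichlet-to-Neumann operator $\Lambda_D$ is a classical pseudodifferential operator with principal symbol $|\xi|$ [21]. By (2.5),
$$L\binom{\dot\eta}{\dot\mu}=\binom{-\mathbf v\cdot\nabla\dot\eta+\dot\mu}{-\mathbf v\cdot\nabla\dot\mu+\varrho\mu_*^2\Delta_S\dot\eta-2\varrho\mu_*\Lambda_D\dot\mu}$$
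up to an operator bounded on $E_j$, for every value of $\beta$. This remainder contains the shape derivative of $\partial_np_1$, which maps $C^{j+1+\beta}$ to $C^{j+\beta}$ by the previous proof.

After conjugation by $\operatorname{diag}((1-\Delta_S)^{1/2},1)$, the displayed operator is a system $\mathcal A$ of order one, with principal symbol
$$a_1=-i\,\mathbf v\cdot\xi+|\xi|\begin{pmatrix}0&1\\-\varrho\mu_*^2&-2\varrho\mu_*\end{pmatrix}.$$
Its eigenvalues are
$$-i\,\mathbf v\cdot\xi+\mu_*|\xi|\Big(-\varrho\pm i\sqrt{\varrho(1-\varrho)}\Big),$$
and their real part $-\varrho\mu_*|\xi|$ is negative.

Replace $|\xi|$ by $\langle\xi\rangle$. For $\operatorname{Re}\zeta\ge0$, the symbols $(|\zeta|+\langle\xi\rangle)(\zeta-a_1)^{-1}$ are then bounded in $S^0_{1,0}$. Quantizing $(\zeta-a_1)^{-1}$ gives a two-sided inverse of $\zeta-\mathcal A$, up to operators of order zero and size $O(|\zeta|^{-1})$. Operators of order zero are bounded on Hölder spaces of noninteger exponent [21]. Hence $L$ is sectorial, with compact resolvent, on $E_j$ with domain $E_{j+1}$. The same holds on the space $X_j$ obtained by replacing $\beta$ by $\beta/2$.

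We conclude by the theorem of Da Prato and Grisvard (see [14, Chapter 4]), whose argument we recall. After subtracting a constant from $L$, suppose that $e^{rL}$ decays exponentially. The norm of $E_j=(X_j,X_{j+1})_{\beta/2,\infty}$ is then equivalent to $\sup_{r>0}r^{1-\beta/2}\|Le^{rL}Z\|_{X_j}$. Duhamel's formula bounds $LZ$ in this norm, because
$$r^{1-\beta/2}\int_0^\infty(r+r')^{\beta/2-2}\,dr'=\frac1{1-\beta/2}.\qquad∎$$

**Lemma 3.3 (Transport with inflow).** *Let $I$ be an interval with left end $\tau_0\ge-\infty$. Let $\mathbf a$ be continuous and $\Lambda(\tau)$-Lipschitz in space. Assume that, for some small $c_0>0$,*
$$|\mathbf a|\le c_0^{-1},\qquad\mathbf a\cdot\nabla\operatorname{dist}(\cdot,S)\ge c_0\quad\text{where }\operatorname{dist}(\cdot,S)\le c_0 .\tag{3.2}$$
*Let $v$ be continuous and solve $\partial_\tau v+\mathbf a\cdot\nabla v=\varphi$ along characteristics. Set $J_\tau=I\cap[\tau-1,\tau]$ and*
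$$\mathcal K(\tau',\tau)=e^{\beta\int_{\tau'}^\tau\Lambda},\qquad\mathcal B(\tau)=|v(\tau_0)|_0+\|v\|_{C^\beta(J_\tau\times S)}+|J_\tau|^{1-\beta}\sup_{J_\tau}|\varphi|_0 .$$
*If $\tau_0=-\infty$, assume that $v\to0$ uniformly as $\tau\to-\infty$, and omit the first term of $\mathcal B$. Then*
$$|v(\tau)|_0\le C(c_0)\Big(\sup_{\tau'\le\tau}\mathcal K(\tau',\tau)\mathcal B(\tau')+\int_{\tau_0}^\tau\mathcal K(\tau',\tau)|\varphi(\tau')|_0\,d\tau'\Big).$$

*Proof.* The uniform bound follows by integration along characteristics. For the Hölder bound, follow two points $z,z'$ backward, until the time $\tau'$ at which one of them reaches $S$ or $\tau'=\tau_0$. Their distance at that time is some $l$ with $l^\beta\le\mathcal K(\tau',\tau)|z-z'|^\beta$. The contribution of $\varphi$ on $[\tau',\tau]$ is controlled by the integral term. If $\tau'=\tau_0$, we are done. If $l\ge c_0$, we use the uniform bound at time $\tau'$.

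Otherwise, by (3.2), the second point reaches $S$ or the initial time after a further time at most $\min(l/c_0,|J_{\tau'}|)$, and moves by at most $Cl$. So the two values of $v$ at time $\tau'$ differ by at most $Cl^\beta\mathcal B(\tau')$. ∎

When $\mathbf a,\varphi$ are continuous in time with values in $C^1$, and the data are $C^1$ and compatible to first order, the method of characteristics gives a $C^1$ solution. Its gradient solves the differentiated equation along characteristics. Lemma 3.3 then applies to the gradient too, zero order terms being handled by Picard iteration.

### 3.2. Proof of Theorem 2.4

We call $(Y_0,w_0)\in E_2\times C^{1+\beta}$ *compatible* if, in the variable $y$, $w_0$ is divergence-free, equals $g$ on the front, and satisfies (2.2). The state of a classical solution is compatible at every time.

**Proposition 3.4.** *Given $\tau_*$ and $Y_*$, every small enough $r>0$ has the following property. Let $|\tau_0-\tau_*|\le r$, and let $(Y_0,w_0)$ be compatible at time $\tau_0$, with*
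$$\|Y_0-Y_*\|_1\le r,\qquad 1+\|Y_0-Y_*\|_2+|w_0|_1\le M_0 .$$
*Then (2.6) has a divergence-free solution, with the regularity of Definition 2.1, on an interval $[\tau_0,\tau_0+\delta(M_0)]$. Any two such solutions coincide near $\tau_0$. The smallness condition on $r$ is locally uniform with respect to $\mu_*$, $\kappa$ and the coefficients.*

*Proof.* On $I=[\tau_0,\tau_0+\delta]$, consider the pairs $(\tilde Z,\tilde w)$ which take the given initial values and satisfy
$$\|\tilde Z\|_2+\|\tilde Z'\|_1\le K,\qquad|\tilde w|_1\le M,\qquad|\partial_\tau\tilde w|_0\le M'.$$
We choose $r,M,K,M',\delta$ in this order, with $\delta\le r$ and $K\delta\le r$. Constants denoted by $C'$ may depend on $M,K,M'$.

*Step 1: the front.* With $L=L(\tau_*)$, solve
$$Z'=LZ+\Theta,\qquad\Theta=F(\tau,Y_*)+(L(\tau)-L)\tilde Z+N(\tau,\tilde Z)+\kappa G(\tau,\tilde Y,\tilde w).\tag{3.3}$$
Since $\|\tilde Z\|_1\le2r$, Lemmas 3.1 and 3.2 give
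$$\|Z\|_2+\|Z'\|_1\le C(M_0+M^2)+CrK.\tag{3.4}$$
This is at most $K$ if $r$ is small and $K=2C(M_0+M^2)$. Moreover, (3.3) shows that $Z'$ is $C'$-Lipschitz in time with values in $E_0$.

*Step 2: the velocity.* Solve the transport equation in (2.6), with $\mathbf a,f,g$ evaluated at $(Y,\tilde w)$. At time $\tau_0$ the fluid enters $O_\tau$ with relative speed $\varrho\mu>0$. Hence (3.2) holds on $I$, with $c_0=c_0(M_0)$, if $\delta$ is small. The data are compatible to first order: the tangential condition is (2.2), and the normal one is $\mathcal R=0$, which holds at $\tau_0$ by (3.3).

On $S$, the gradient of $w$ is given by
$$\nabla_Sw=\nabla_Sg,\qquad(\mathbf a\cdot\nu)\,\partial_\nu w=f-cg-\partial_\tau g-\mathbf a\cdot\nabla_Sg.\tag{3.5}$$
By Step 1 and Lemma 3.1, it is $C'$-Lipschitz in time with values in $C^\beta(S)$. Its norm in $C^\beta(I\times S)$ is therefore at most $CM_0+C'\delta^{1-\beta}$. Lemma 3.3, applied to $w$ and $\nabla w$, gives for small $\delta$
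$$\sup|w|_1\le C(M_0)+C'\delta^{1-\beta}(1+\sup|w|_1).$$
So $|w|_1\le M:=2C(M_0)$. The equation bounds $|\partial_\tau w|_0$ in terms of $M$ and $K$, and this defines $M'$.

*Step 3: contraction.* For two pairs, set
$$d_Z=\sup\big(\|Z-\hat Z\|_1+\|Z'-\hat Z'\|_0\big),\qquad d_w=\sup|w-\hat w|_0 .$$
Our set is complete for these distances. Let $\tilde d_Z,\tilde d_w$ be the distances between two inputs. Their fronts differ by at most $\delta\tilde d_Z$ in $E_0$, so (3.1) with $j=0$ gives
$$d_Z\le(Cr+C'\delta)\tilde d_Z+C'\tilde d_w .$$
The difference $v=w-\hat w$ solves
$$\partial_\tau v+\mathbf a\cdot\nabla v+cv=f-\hat f-(\mathbf a-\hat{\mathbf a})\cdot\nabla\hat w .\tag{3.6}$$
Its boundary value vanishes at $\tau_0$ and is $C'd_Z$-Lipschitz in time with values in $C^\beta(S)$. By Lemma 3.3,
$$d_w\le C'\delta^{1-\beta}(d_Z+\tilde d_w).$$
The map is thus a contraction for $d_Z+4C'd_w$, if $r$ and $\delta$ are small.

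Its fixed point solves (2.6), and is divergence-free by Lemma 2.3. Any two solutions belong, for a short time, to a set of the same form with larger constants. Hence they coincide near $\tau_0$. Finally, $r$ depends only on the constants $C$, and (3.1) is stable under small perturbations of $L$. ∎

To obtain Theorem 2.4, take $t_*=-1$, $\xi=0$, and use the initial front and its speed as $D$ and $Y_*$. For a short time, the conditions $p>0$, $\mu>0$, $\varrho<1$ and $\|Z\|_1\le r$ persist. Local uniqueness then applies at each time. ∎

## 4. Proof of the theorem at the onset of congestion

By a Galilean transformation we assume $x_*=V_*=0$, and we take $\xi=0$. By Taylor's formula, $W$ and $h$ are smooth functions of $(\sqrt s,y)$ up to $s=0$. At $s=0$, that is at $\tau=-\infty$,
$$\kappa=0,\quad\varrho=1,\quad B=-\tfrac y2,\quad h=h_0:=q-\alpha,\quad W=\nabla V(t_*,0)\,y,\quad\operatorname{div}W=-\alpha .$$
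The last identity is the continuity equation at $(t_*,0)$.

### 4.1. The self-similar profile

The definitions of $p_*$ and $Q$ are equivalent to
$$q=\alpha Q+p_*|\nabla Q|^2,\qquad p_*\Delta Q=\alpha.\tag{4.1}$$
Take
$$D=\mathcal E,\qquad\mu_*=\frac{y\cdot\nu}2=\frac1{|\nabla Q|},\qquad w_*=\nabla V(t_*,0)\,y+p_*\nabla Q.$$
On $S$ we have $h_0=p_*|\nabla Q|^2>0$, so that $g=w_*$ and $h_0\mu_*^2=p_*$. The field $w_*$ is linear and divergence-free. Thus $(w_*,p_*)$ is a steady solution of (2.3)–(2.4) with the limiting coefficients, and $F(-\infty,Y_*)=0$ by Lemma 2.3.

**Lemma 4.1.** *All eigenvalues of $L=L(-\infty)$ have real part at most $-d/2$.*

*Proof.* Let $P$ be a homogeneous harmonic polynomial of degree $m$, and $b_m=(d+m)/2$. Define two functionals of $Y$ by
$$\mathcal M=\int_Oh_0P,\qquad\mathcal N=\int_\Gamma h_0\mu P-\alpha\int_OP .$$
With the limiting coefficients, $\mathcal DW=-W/2+\mu\,\partial_nW$. The equation $\mathcal R=0$ becomes
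$$\mathcal D(h_0\mu)+\tfrac12h_0\mu+h_0\mu^2H-\alpha\mu+\partial_np=0,$$
where $p$ is harmonic and equals $h_0\mu^2$ on $\Gamma$. We also have
$$\mathcal DP=-\tfrac m2P+\mu\,\partial_nP,\qquad\operatorname{div}_\Gamma(B+\mu n)=-\tfrac{d-1}2+\mu H.$$
Differentiating in the direction of the vector field $F(-\infty,\cdot)$, we get
$$\frac d{d\tau}\int_\Gamma h_0\mu P=-b_m\int_\Gamma h_0\mu P+\alpha\int_\Gamma\mu P+\int_\Gamma(p\,\partial_nP-P\,\partial_np).$$
The last integral vanishes by Green's formula. Moreover, for $\varphi$ homogeneous of degree $l$,
$$\frac d{d\tau}\int_O\varphi=\int_\Gamma\mu\varphi-\frac{d+l}2\int_O\varphi .$$
Consequently, at every state near $Y_*$,
$$d\mathcal N(F)=-b_m\mathcal N,\qquad d\mathcal M(F)=\mathcal N-(b_m+1)\mathcal M .$$
Differentiate these identities at $Y_*$, where $F=0$. If $LZ=\zeta Z$, with $Z=(\dot\eta,\dot\mu)$, then
$$(\zeta+b_m)\,d\mathcal N(Z)=0,\qquad(\zeta+b_m+1)\,d\mathcal M(Z)=d\mathcal N(Z).$$
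If $\operatorname{Re}\zeta>-d/2$, both differentials vanish, for every $P$.

Harmonic polynomials are dense in $C(S)$. Indeed, $P\mapsto\Delta((1-Q)P)$ is injective by the maximum principle, hence bijective on polynomials of bounded degree. So every polynomial agrees on $S$ with a harmonic one. Now $d\mathcal M(Z)=\int_Sh_0P\dot\eta$ gives $\dot\eta=0$, and then $d\mathcal N(Z)=\int_Sh_0P\dot\mu$ gives $\dot\mu=0$. ∎

### 4.2. Proof of Theorem 2.5

*Step 1: an invariant set.* On $(-\infty,\tau_1]$, consider the pairs satisfying
$$\|\tilde Z\|_2+\|\tilde Z'\|_1\le K\sqrt s,\qquad|\tilde w-w_*|_1+|\partial_\tau\tilde w|_0\le M\sqrt s .$$
We choose $K$, then $M$, and then $\tau_1$ so that $(K+M)^2e^{\tau_1/2}$ is small.

The coefficients differ from their limits by $O(\sqrt s)$, together with their derivatives in $(\tau,y)$. Hence, in (3.3) with $L=L(-\infty)$, we have $\|\Theta\|_1\le C\sqrt s$. Lemmas 3.2 and 4.1, with $\sigma=1/2$, give a solution such that $\|Z\|_2+\|Z'\|_1\le C\sqrt s$. This fixes $K$. As before, the equation gives $\|Z''\|_0\le C_K\sqrt s$.

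We look for $w=w_*+v$, where
$$\partial_\tau v+\mathbf a\cdot\nabla v+cv=\varphi:=f-\mathbf a\cdot\nabla w_*-cw_*,\qquad v|_S=g-w_* ,$$
with $\mathbf a,f,g$ evaluated at $(Y,\tilde w)$. By Lemma 3.1,
$$|\mathbf a+z/2|_1+|\varphi|_1+|\partial_\tau\mathbf a|_0+|\partial_\tau\varphi|_0\le C_K\sqrt s.$$
Thus (3.2) holds, and $\mathbf a$ has a Lipschitz constant $\Lambda$ with $\beta\Lambda<1/2$. By (3.5), the boundary values of $v$ and $\nabla v$ are at most $C_K\sqrt s$ in $C^\beta(J_\tau\times S)$. The gradient solves
$$(\partial_\tau+\mathbf a\cdot\nabla)\nabla v=\nabla\varphi-\nabla v\,(\nabla\mathbf a+cI),\qquad|\nabla\mathbf a+cI|_0\le C_K\sqrt s .$$
Since $\beta\Lambda<1/2$, Lemma 3.3 allows us to absorb the last term. We obtain $|v|_1\le C_K\sqrt s$, and then $|\partial_\tau v|_0\le C_K\sqrt s$. This fixes $M$. To construct $v$, cut off $\varphi$ and $g-w_*$ for $\tau\le-n$, start from zero, and let $n\to\infty$ using these bounds.

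*Step 2: existence.* We use the unweighted distances $d_Z,d_w$ of Section 3, and set $\kappa_1=\kappa(\tau_1)$. Lemma 3.2 with $\sigma=0$ gives
$$d_Z\le o(1)\,\tilde d_Z+C\kappa_1\tilde d_w\qquad(\tau_1\to-\infty).\tag{4.2}$$
Since $(\sqrt\kappa)'=c\sqrt\kappa$, multiplication by $\sqrt\kappa$ removes the zero order term in (3.6). Lemma 3.3, again with $\beta\Lambda<1/2$, gives
$$d_w\le Cd_Z+C\kappa_1\tilde d_w .\tag{4.3}$$
So the map is a contraction for $d_Z+\sqrt{\kappa_1}\,d_w$.

At the fixed point, $\theta=\operatorname{div}w$ vanishes on the front and tends to $0$ as $\tau\to-\infty$. Since $\kappa$ is integrable at $-\infty$, Lemma 2.3 gives $\theta=0$. The stated expansions follow from the bounds of Step 1, and in particular $p>0$.

It remains to check that $\varrho<1$ outside $\Omega_t$. There $Q(x)\ge s(1-C\sqrt s)$. By (4.1), for small $|x|$,
$$1-\varrho=q(x)-\alpha s+O(|x|^3)\ge p_*|\nabla Q(x)|^2-C|x|^3>0.$$
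Away from the origin, the inequality follows from nondegeneracy and continuity.

*Step 3: every regular onset has the same profile.* Consider any classical solution with a regular onset. Its pressure is bounded, by (2.4) and the maximum principle. Subtracting the equations of the free flow from (1.1), we get
$$\partial_t^2\big[(1-\varrho)\mathbf 1_{\Omega_t}\big]=\operatorname{div}\operatorname{div}\big[(u\otimes u-\varrho V\otimes V)\mathbf 1_{\Omega_t}\big]+\Delta p,$$
and all terms vanish for $t<t_*$. Set
$$\Pi_s(y)=s^{-2}\int_{t_*}^t(t-t')\,p(t',Ry)\,dt'.$$
This function is nonnegative and bounded. Since $u$ and $V$ are $O(\sqrt s)$ in $\Omega_t$, two integrations in time give
$$\Delta\Pi_s=h\mathbf 1_{O_\tau}+\operatorname{div}\operatorname{div}\,O_{L^\infty}(s).$$
Because $\mu>0$, the free flow carries $\Omega_{t'}$ into $\Omega_t$ for $t'<t$. So $\Pi_s$ is supported within distance $O(s)$ of $O_\tau$.

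Along a subsequence of any sequence $s\to0$, the domains converge in $C^3$ to some $O$, and $\Pi_s$ converges weakly to some $\Pi\ge0$. Then $\Delta\Pi=h_0\mathbf 1_O$, so $\Pi$ is $C^1$, and $\Pi=0$ outside $O$. The constraint $\varrho<1$ gives $h_0\ge0$ outside $O$.

By (4.1), the function $\Pi_*=\frac{p_*}2(1-Q)_+^2$ has the same properties with $\mathcal E$ in place of $O$. Therefore
$$-\int|\nabla(\Pi-\Pi_*)|^2=\int_{O\setminus\mathcal E}h_0\Pi+\int_{\mathcal E\setminus O}h_0\Pi_*\ge0 .$$
Hence $\Pi=\Pi_*$ and $O=\mathcal E$.

It follows that $\Gamma_\tau$ is a normal graph over $S$ for $\tau$ near $-\infty$, with $\eta\to0$, and that $\|Y\|_2$ and $|w|_1$ are bounded. By (2.6), $\|Y'\|_1$ is bounded, so $\partial_\tau\eta=F_1$ is Lipschitz in $\tau$. Together with $\eta\to0$, this forces $\partial_\tau\eta\to0$, that is, $\mu\to\mu_*$ uniformly. By interpolation, $\|Z\|_1\to0$.

*Step 4: uniqueness.* Estimates (4.2) and (4.3) require only that $\|Z\|_1$ be small and that $\|Z\|_2,|w|_1$ be bounded, provided the field $\mathbf a$ in (3.6) is that of the constructed solution. They show that the two solutions coincide near $\tau=-\infty$. Proposition 3.4 extends this up to $\tau_1$, if $\tau_1$ was taken negative enough. ∎

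### 4.3. Proof of Proposition 2.6

In the polynomial $t\mapsto\det(I+t\nabla u_0)$, the coefficients of positive degree are null Lagrangians, so they have zero integral. If the first two vanish identically, then $\operatorname{div}\operatorname{div}(u_0\otimes u_0)=0$, and testing against $|x|^2$ gives $u_0=0$. Otherwise the highest nonzero coefficient is negative somewhere, and $\Psi$ vanishes at a first finite time $t_*$.

Openness follows from the implicit function theorem applied to $(\Psi,\nabla_a\Psi)=0$.

For density, we may assume $u_0\not\equiv0$. The function $\psi(t)=\min_a\Psi(t,a)$ is Lipschitz on $[0,t_*]$. For almost every small $\epsilon>0$, it is therefore differentiable, with nonzero derivative, at every point of $[\psi=\epsilon]$. Let $t_\epsilon$ be the first such point, and let $a_\epsilon$ minimize $\Psi(t_\epsilon,\cdot)$. Then $\partial_t\Psi(t_\epsilon,a_\epsilon)=\psi'(t_\epsilon)<0$.

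Choose a cut-off $0\le\chi\le1$, supported in the ball, and equal to $1$ near the compact set where $\min_{t\le t_*}\Psi\le(1-\rho_\infty)/2$. Replace $\rho_0$ by
$$\rho_0+\epsilon\chi\,(1-|a-a_\epsilon|^2).$$
The new datum is nondegenerate at $(t_\epsilon,a_\epsilon)$. ∎

## 5. A convergent flow: proof of global existence

### 5.1. An explicit solution and its linear stability

Let $T(a)=\sqrt{\lambda^2|a|^2+1/4}$. The radial map $a\mapsto a+t\bar u_0(a)$ has a differential with eigenvalues
$$1-\frac{(1-\lambda)t}{T},\qquad1-\frac{(1-\lambda)t}{4T^3}.\tag{5.1}$$
For $t\le T(a)$ both are at least $\lambda$, and their product equals $\lambda^2$ only at $(t,a)=(\frac12,0)$. The datum is nondegenerate, with $t_*=\frac12$, $\alpha=4k$, $q=8k|y|^2$, and hence $p_*=k$, $Q=|y|^2$.

At time $T(a)$, the particle $a$ is at the point $\lambda a$. So on the circle $|x|=R=\sqrt{t^2-1/4}$,
$$V\cdot n=-\frac{kR}t,\qquad\varrho=\frac{\lambda t^2}{t^2-(1-\lambda)/4},\qquad\varrho\mu=\frac tR .$$
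These formulas show that (2.1) is satisfied by
$$\Omega_t=\big[\,|x|^2<t^2-\tfrac14\,\big],\qquad u=0,\qquad p=k.$$

In the variables of Section 2.2, this solution occupies the fixed unit disc $D$, with $w=0$ and $\bar Y(\tau)=(0,\bar\mu(\tau))$. Its coefficients are smooth near $S$, and $\bar h,\bar\varrho,\bar\mu$ have positive lower bounds. They are smooth in $\sqrt s$ at $s=0$. By homogeneity, they are also smooth in $1/s$ at $s=\infty$, where
$$\kappa=\vartheta=1,\qquad c=0,\qquad W=-k\frac y{|y|},\qquad\varrho=\lambda^2\Big(1+\frac k{|y|}\Big),\qquad\bar\mu=\frac1\lambda .$$
Thus $\bar L(\tau)=\partial_Y\bar F(\tau,\bar Y(\tau))$ is continuous on $[-\infty,+\infty]$ with values in $\mathcal L(E_1,E_0)$. We use the weight $\mathfrak m=(1+s)^{-\gamma}$.

**Lemma 5.1.** *If $Z$ is bounded in $E_1$ on $(-\infty,\tau_1]$ and $Z'=\bar L(\tau)Z+\Theta$, then*
$$\sup\mathfrak m^{-1}\big(\|Z\|_1+\|Z'\|_0\big)\le C\sup\mathfrak m^{-1}\|\Theta\|_0,$$
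*with $C$ independent of $\tau_1$.*

*Proof.* We first compute the eigenvalues $\zeta$ of $\bar L(+\infty)$. By rotation invariance, it suffices to consider angular modes of order $\pm m$, with $m\ge0$. Write $\delta$ for first variations. The first equation gives $\delta\mu=(\zeta+1)\eta$, so $\eta\neq0$. Also $\delta\varrho=-\lambda(1-\lambda)\eta$. Hence
$$\delta(h\mu)=(1-\lambda)(\zeta+2)\eta,\qquad\delta p=k(\zeta+1)\eta+(1-k)\,\delta(h\mu).$$
The variation of $g$ has normal part $\delta(h\mu)$ and tangential part $-k\nabla_S\eta$. At the base state $g=0$, $\varrho\mu=1$ and $p$ is constant. The linearization of $\mathcal R=0$ is therefore
$$(\zeta+1)\,\delta(h\mu)+km^2\eta+m\,\delta p=0 .$$
This reduces to
$$(\zeta+m+1)(\zeta+m+2)+k\,m(m-1)=0,$$
so $\operatorname{Re}\zeta\le-1<-\gamma$.

Now fix a large $\tau_2$. On $(-\infty,-\tau_2]$, apply Lemma 3.2 to $\bar L(-\infty)$ with $\sigma=0$, which Lemma 4.1 permits, and absorb $(\bar L(\tau)-\bar L(-\infty))Z$. On $[-\tau_2,\tau_2]$, freeze the operator on finitely many short intervals. Beyond $\tau_2$, use $\bar L(+\infty)$ with $\sigma=-\gamma$. ∎

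### 5.2. Proof of Theorem 2.7

*Step 1: the perturbed coefficients.* The perturbed datum is nondegenerate, with $(t_*,x_*,V_*)$ close to $(\frac12,0,0)$. For small $\epsilon_0$, the eigenvalues (5.1) are bounded below on the region $t\le(1+\epsilon_0)T(a)$. The image of this region contains, for some $\epsilon_1>0$, all points with
$$t\le\tfrac12+\epsilon_1\qquad\text{or}\qquad|x|\ge(1-3\epsilon_1)\sqrt{t^2-1/4}.$$
The perturbation affects only a compact part of the region. So the perturbed free flow is defined on a slightly smaller set of the same form. There it is $C^\infty$-close to the unperturbed flow, and equal to it for large $t$.

Take $\xi(t)=\chi(t)(x_*+(t-t_*)V_*)$, with $\chi=1$ for $t\le1$ and $\chi=0$ for $t\ge2$. On $1-\epsilon_1\le|y|\le2$, the coefficients then differ from the unperturbed ones by at most $\delta_0/(1+s)$, with any fixed number of derivatives. Here $\delta_0$ tends to $0$ with the perturbation. For bounded $s$, this follows from Taylor's formula at $(t_*,x_*)$ and continuity. For large $s$, the only change is the time shift $t_*-\frac12$.

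Fix a small $r$, and then $\delta_0\ll r$. By compactness of $[-\infty,+\infty]$, this $r$ is admissible in Proposition 3.4 at every state $(\tau,\bar Y(\tau))$. Let $Z=Y-\bar Y$. The ellipse $\mathcal E$ is close to the disc, so Theorem 2.5 gives $\|Z\|_1\le r\mathfrak m/2$ near $\tau=-\infty$. We assume that
$$\|Z\|_1\le r\,\mathfrak m\tag{5.2}$$
up to some time, and improve this bound. The domains $O_\tau$ are then $C^{2+\beta}$-close to the disc, so all elliptic estimates below are uniform.

*Step 2: the vorticity.* Let $\omega=\operatorname{curl}w$. Relation (2.2) reads $\varrho\,\omega=\operatorname{curl}W-\kappa h\,\partial_{\mathbf t}(h\mu)$ on the front. Both this expression and $g$ vanish for the radial solution. Therefore
$$\|g\|_{C^{1+\beta}(\Gamma_\tau)}+\|\omega\|_{L^\infty(\Gamma_\tau)}\le Cr\mathfrak m .$$
The physical vorticity $\omega/(1+s)$ is constant along trajectories. So a particle absorbed at time $s'$ carries
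$$|\omega|\le Cr(1+s)(1+s')^{-1-\gamma}.\tag{5.3}$$
By incompressibility, the particles already in the saturated zone at time $s'$ fill an area at most $CR(s')^2/R(s)^2$ in $O_\tau$. We sum over dyadic ranges of $1+s'$. Since $\frac43(1+\gamma)>2$, we obtain
$$\|\omega\|_{L^{4/3}}\le Cr(1+s)^{-1/2},\qquad\|\omega\|_{L^\infty}\le Cr(1+s).$$

Write $w=\nabla^\perp\psi+\nabla\phi$. Here $\Delta\psi=\omega$ with $\psi=0$ on $\Gamma_\tau$, and $\phi$ is harmonic with $\partial_n\phi=g\cdot n$. Then $|\nabla\phi|_1\le Cr\mathfrak m$. The gradient of the Green function is bounded by $C/|y-y'|$. With the $H^2$ estimate for $\psi$, this gives
$$\|w\|_{L^4}\le Cr(1+s)^{-1/2},\qquad\|w\|_{L^\infty}+\|\nabla w\|_{L^2}\le C\|\omega\|_{L^{4/3}}^{2/3}\|\omega\|_{L^\infty}^{1/3}+Cr\le Cr.\tag{5.4}$$

In particular, the front outruns the vorticity it creates. A particle absorbed at time $s'$ lies within distance $2R(s')+Crs$ of $\xi(t)$. If it is in the region $|y|\ge\frac12$, then $R(s')\ge R(s)/8$. So (5.3) gives $|\omega|\le Cr\mathfrak m$ in this region. Local elliptic estimates up to the boundary yield, for each $l<\infty$,
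$$\|w\|_{W^{1,2l}(O_\tau\cap[|y|>2/3])}\le C_l\,r(1+s)^{-1/2}.\tag{5.5}$$

*Step 3: the action of the fluid on the front.* We have $-\Delta p_2=\operatorname{div}\operatorname{div}(w\otimes w)$. Let $\chi_0$ be a cut-off equal to $1$ for $|y|\le\frac34$ and supported in $|y|<\frac45$. We split $p_2$ into two solutions of Dirichlet problems.

The part generated by $\chi_0\,w\otimes w$ has $L^2$ norm at most $C\|w\|_{L^4}^2$, by duality with the $H^2$ estimate. It is harmonic near $\Gamma_\tau$ and vanishes on $\Gamma_\tau$, so it satisfies the same bound in $C^{1+\beta}$ near $\Gamma_\tau$.

The other part has the source
$$(1-\chi_0)\operatorname{tr}\big((\nabla w)^2\big)-2\nabla\chi_0\cdot(w\cdot\nabla w)-D^2\chi_0(w,w).$$
By (5.5), its $L^l$ norm is at most $Cr^2/(1+s)$. Choosing $l$ such that $W^{2,l}\subset C^{1+\beta}$, we conclude that
$$\|G\|_0\le\frac{Cr^2}{1+s}.$$
Thus $Z'=\bar L(\tau)Z+\Theta$ with $\|\Theta\|_0\le C(\delta_0+r^2)\mathfrak m$. Lemma 5.1 gives
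$$\|Z\|_1+\|Z'\|_0\le C(\delta_0+r^2)\,\mathfrak m\le\tfrac r2\,\mathfrak m .\tag{5.6}$$
By continuity, (5.2) to (5.6) hold as long as the solution exists.

*Step 4: the unilateral conditions.* By the maximum principle, $p_1=k+O(r\mathfrak m)$. Next, $-\Delta p_2=-2\det\nabla w$. Wente's inequality [22], whose constant is conformally invariant, gives
$$\|p_2\|_{L^\infty}\le C\|\nabla w\|_{L^2}^2\le Cr^2.$$
So the physical pressure is $k+O(r)$, which is positive. Also $\mu>0$, by (5.6).

Outside $\Omega_t$ we have $|x-\xi|^2\ge(1-r)^2s$. In a fixed neighbourhood of $(t_*,x_*)$, Taylor's formula then gives $\varrho<1$, because $q$ and $\alpha$ are close to $8k|y|^2$ and $4k$. Outside that neighbourhood, (5.1) bounds $1-\bar\varrho$ from below on $[|y|\ge1]$. By Step 1, $\varrho<1$ on $[|y|\ge1-r]$ there as well.

*Step 5: continuation.* Suppose that the maximal time $\tau_1$ is finite. Constants may now depend on $\tau_1$.

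By (5.6), $Y$ is bounded in $E_1$ and Lipschitz with values in $E_0$. By interpolation, $\nabla\mu$ is $C^\beta$ jointly in $(\tau,z)$. So is the boundary value of $\omega$, by (2.2). Since $\omega$ is bounded, $w$ is uniformly Hölder continuous, and (3.2) holds on $[\tau_1-1,\tau_1)$.

We can now follow Wolibner's argument [23]. The classical logarithmic estimate is
$$\|\nabla w\|_{L^\infty}\le C\log(2+|\omega|_0).$$
Lemma 3.3, applied to $\omega/(1+s)$, then gives
$$\log(2+|\omega(\tau)|_0)\le C+C\int_{\tau_1-1}^\tau\log(2+|\omega|_0).$$
By Gronwall's lemma $|\omega|_0$ is bounded, and by the Schauder estimates so is $|w|_1$.

Use $\bar Y(\tau_1)$ as reference state on $[\tau_0,\tau']$, with $\tau_0$ fixed close to $\tau_1$ and $\tau'<\tau_1$. Estimate (3.4) holds with $K$ replaced by the supremum of its left-hand side, and this term can be absorbed. So $\|Y\|_2$ stays bounded as $\tau'\to\tau_1$.

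Proposition 3.4 now gives a uniform existence time from all instants close to $\tau_1$, which is a contradiction. The solution is global, and the same proposition gives its uniqueness. The stated estimates follow from (5.4), (5.6), Step 4 and (2.1), if $r$ is small compared with $\varepsilon$. ∎

## 6. Modelling issues, extensions

Theorem 2.5 shows that congestion starts abruptly. The pressure equals $p_*+o(1)$ as soon as the saturated zone exists, although the density and velocity jumps start from zero. Lemma 3.2 shows that inelastic accretion damps a corrugation of frequency $\xi$ at the rate $\varrho\mu|\xi|$, to leading order. Theorem 2.7 does not assert that the fluid comes to rest: the vorticity created at the front remains in the saturated zone forever.

The existence part of Theorem 2.5 uses only the smoothness of the coefficients in $(\sqrt s,y)$ and their values at $s=0$. It therefore also applies when a smooth barotropic pressure $\pi(\rho)$ is added to (1.1), provided the unconstrained flow is smooth and reaches density $1$ in the same nondegenerate way. The only change is the term $\pi(\varrho)-\pi(1)=O(s)$ added to $e$.

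Three limitations should be kept in mind. First, uniqueness is proved among classical solutions only. Second, the global theorem is two-dimensional and perturbative, and concerns an unlimited supply of matter. Third, we do not treat the merging of saturated zones, their contact with walls or vacuum, or their dissolution when the pressure vanishes. Describing these events is the next step toward a theory of (1.1) for general data and large times.
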